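\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\K}{K}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\df}{def}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}

\begin{document}

\title[Schinzel's conjecture on lacunary polynomials]{A proof of Schinzel's conjecture on the factorization of lacunary polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Schinzel's 1965 conjecture on the factorization of the non-cyclotomic part of $F(t^{a_1},\dots,t^{a_k})$. The result holds for every $F$, reciprocal or not, and for exponent vectors in every direction. Our irreducibility criterion applies as soon as the exponents satisfy no linear relation of size at most a fixed power of the degree and logarithmic height of $F$. Among the applications, we completely factor all but finitely many of the polynomials attached to Dehn fillings of the figure-eight knot and to the $(-2,3,3+2n)$ pretzel knots.
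\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to determine the factorization over $\Q$ of
\[
F_a(t)=F(t^{a_1},\dots,t^{a_k}),
\]
where $F$ is a Laurent polynomial in $x=(x_1,\dots,x_k)$ and $a\in\Z^k$. Irreducibility is meant in the ring of Laurent polynomials over $\Q$, where monomials are units. An irreducible $F$ is \emph{cyclotomic} if it divides $x^v-1$ for some $v\ne0$. The \emph{non-cyclotomic part} $\K F$ is what remains of $F$ when all cyclotomic factors are removed. We call $F$ \emph{reciprocal} if $F(x_1^{-1},\dots,x_k^{-1})$ is a unit times $F$.

There is one evident source of factors of $F_a$. For an integer matrix $M$ with $k$ rows, let $F(x^M)$ be the result of replacing each $x_i$ by $\prod_j x_j^{m_{ij}}$. If $a=Mb$, then $F_a=F(x^M)_b$, so a factorization of $F(x^M)$ gives one of $F_a$. In 1965, A.~Schinzel \cite{S65} conjectured that, for given $F$, finitely many such substitutions account for the whole factorization of $\K F_a$. He proved this for $k=1$. He later obtained the corresponding statement for the non-reciprocal factors of $F_a$ \cite{S69} and, using a theorem of E.~Bombieri and U.~Zannier, the conjecture itself for non-reciprocal irreducible $F$ (see \cite{S99,S00}). The method compares $F_a=gh$ with $g(t)h(1/t)$, and it gives no information when both factors are reciprocal. F.~Amoroso and M.~Sombra \cite{AS} proved a function field analogue and recorded the conjecture as open for $k\ge2$.

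The reciprocal case is the one that often occurs in geometry. M.~Filaseta \cite{Fil} studied $F(t,t^n)$ with a view to the polynomials
\begin{gather}
t^{4a_1}-t^{2a_1}-t^{a_2}-2-t^{-a_2}-t^{-2a_1}+t^{-4a_1},\label{eight}\\
t^{4n}+(-t^3+4t^2-8+4t^{-2}-t^{-3})t^{2n}+1.\label{pretzel}
\end{gather}
These govern the trace fields of the Dehn fillings of the figure-eight knot and of the $(-2,3,3+2n)$ pretzel knots \cite{MM}. He showed that, for suitable large exponents, all their irreducible factors are reciprocal. He also noted that V.~Dimitrov's theorem \cite{Dim} gives a linear lower bound for the degrees of the non-cyclotomic factors. This bounds the number of such factors, but does not show that there is only one.

We say that $F$ is \emph{irreducible along $a$} if $F(x^M)$ is irreducible for every non-singular $k\times k$ integer matrix $M$ with $a\in M\Z^k$. Write $|v|$ for the maximum norm, $\deg F$ for the largest $|v|$ such that $x^v$ occurs in $F$, and $\|F\|$ for the sum of the absolute values of the coefficients. Put
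\begin{gather*}
S(F)=2+\deg F+\log\|F\|,\\
\rho(a)=\min\{|v|: v\in\Z^k,\ v\neq0,\ a\cdot v=0\},
\end{gather*}
with $\min\emptyset=\infty$. We prove the following.

\begin{theorem}\label{main}
For each $k\ge1$ there is a constant $C=C(k)$ with the following property. Let $F\in\Z[x_1^{\pm1},\dots,x_k^{\pm1}]$ be irreducible and not cyclotomic, and let $a\in\Z^k$ satisfy $\rho(a)>S(F)^C$. Then $\K F_a$ is irreducible if and only if $F$ is irreducible along $a$.
\end{theorem}

\begin{theorem}[Schinzel's conjecture]\label{conj}
For each non-zero $F\in\Q[x_1^{\pm1},\dots,x_k^{\pm1}]$ there is a finite set $\Omega$ of $k\times k$ integer matrices with the following property. Every $a\in\Z^k$ with $F_a\ne0$ can be written as $a=Mb$, with $M\in\Omega$ and $b\in\Z^k$, in such a way that if $\K F(x^M)=\prod P^{e_P}$ is the factorization into powers of distinct irreducibles, then so is
\[
\K F_a=\prod(\K P_b)^{e_P}.
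\]
If $\rho(a)$ is large in terms of $F$, then $M$ can be taken non-singular.
\end{theorem}

On applying Theorem~\ref{conj} to linear forms, we see that the number of non-cyclotomic irreducible factors of a non-zero $f\in\Z[t]$ is bounded in terms of $\|f\|$ alone.

For $a=(1,n)$ we have $\rho(a)=n$. Irreducibility along $a$ then means that $F(x,x^ey^\ell)$ is irreducible whenever $\ell\ge1$ and $e\equiv n\pmod\ell$. By Lemma~\ref{isog} below only boundedly many $\ell$ matter, so for large $n$ this follows from the hypotheses of \cite[Theorem~1.1]{Fil}. Thus ``non-reciprocal part'' may be replaced there by ``non-cyclotomic part''. The bounds on $n$ in \cite{FFK,Fil} are exponential in the sum of the squares of the coefficients, whereas ours is polynomial in the degree and in $\log\|F\|$. We do not compute $C$. The example $t^n-t-(2^n-2)$ shows that some power of $\log\|F\|$ is needed.

Section~\ref{several} contains the facts we need about polynomials in several variables. The main step is in Section~\ref{traces}. There we show, for a root $\alpha$ of $F_a$ and a suitable polynomial $B$ of low degree, that almost all the traces $\Tr(B_a(\alpha)\alpha^e)$ vanish. The reason is that, since $F_a$ is lacunary, the $p$-adic Frobenius acts on its roots, modulo a high power of $p$, through rational functions of low degree in $\alpha^{a_1},\dots,\alpha^{a_k}$. In Section~\ref{one} we locate the non-zero traces and prove both theorems. Section~\ref{apps} treats three examples, including \eqref{eight} and \eqref{pretzel}.

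Several ingredients have well-known sources. Frobenius congruences are played against archimedean estimates in the work of E.~Dobrowolski \cite{Dob} and Dimitrov \cite{Dim}. The degree bound for a lift of Frobenius is the overconvergence of B.~Dwork \cite{Dw} and of P.~Monsky and G.~Washnitzer \cite{MW}. Our determinant estimate is in the spirit of E.~Bombieri and J.~Pila \cite{BP}. Lemma~\ref{isog} is a form of results of Ritt and Gourin (see \cite{Gou}), the gap principle \eqref{gap} is H.~W.~Lenstra's \cite{Len}, and the differentiation in Lemma~\ref{prime} is modelled on an argument of M.~Raynaud \cite{Ray}.

\section{Factorization of polynomials in several variables}\label{several}

Implied constants depend at most on $k$. We write $\mathrm h$ for the logarithmic Weil height. Dobrowolski's theorem \cite{Dob} gives
\begin{equation}\label{dob}
\mathrm h(\alpha)\gg d^{-1}(\log 3d)^{-3}
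\end{equation}
if $\alpha\neq0$ has degree $d$ and is not a root of unity. Capelli's theorem (see \cite{S00}) says that $z^e-\eta$ is reducible over a field of characteristic $0$ if and only if $\eta$ is an $\ell$th power for a prime $\ell\mid e$, or $4\mid e$ and $\eta$ is $-4$ times a fourth power.

For a lattice $\Lambda\subset\Q^k$, let $\Q[\Lambda]$ be the ring of Laurent polynomials with exponents in $\Lambda$. Put
\[
\Lambda_a=\{v\in\Q^k: a\cdot v\in\Z\}.
\]
If $\Lambda\subset\Lambda_a$, then $x^v\mapsto t^{a\cdot v}$ defines a homomorphism $H\mapsto H_a$ on $\Q[\Lambda]$. Taking $\Lambda=(M^{T})^{-1}\Z^k$, we see that $F$ is irreducible along $a$ if and only if it is irreducible in $\Q[\Lambda]$ whenever $\Z^k\subset\Lambda\subset\Lambda_a$. We call $a\cdot v$ the \emph{weight} of $x^v$. The \emph{width} of a polynomial is the difference between the largest and smallest weights of its terms. Widths add under multiplication.

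\begin{lemma}\label{isog}
Let $F\in\Z[x^{\pm1}]$ be irreducible and not cyclotomic, and let $\Lambda\supset\Z^k$ be a lattice. No factor of $F$ in $\Q[\Lambda]$ is cyclotomic. Moreover:
\begin{itemize}
\item[(i)] If the Newton polytope of $F$ has dimension at least $2$, there is a positive integer $c\le8(\deg F)^2$, independent of $\Lambda$, such that each divisor of $F$ in $\Q[\Lambda]$ is a monomial times an element of $\Q[\Lambda\cap c^{-1}\Z^k]$.
\item[(ii)] If $F$ is reducible in $\Q[\Lambda]$, then it is reducible in $\Q[\Lambda\cap c^{-1}\Z^k]$ for some positive integer $c\le S(F)^{O(1)}$.
\end{itemize}
\end{lemma}

\begin{proof}
If $F$ had a factor in common with $x^v-1$, it would divide $x^{ev}-1$ whenever $ev\in\Z^k$. This proves the first assertion.

For (i), normalize polynomials so that the lexicographically least term is $1$. Galois automorphisms and the substitutions $x^v\mapsto\chi(v)x^v$, for characters $\chi$ of $\Lambda/\Z^k$, permute the normalized irreducible factors of $F$ in $\overline\Q[\Lambda]$. The product over an orbit lies in $\Q[\Z^k]$, as does its cofactor, so it equals $F$. Hence all the factors, say $\nu$ in number, have the same support. This support and $\Z^k$ generate a lattice in which $\Z^k$ has some index $c$, and the action of the characters shows that $c\le\nu$. Project onto two coordinates so that the Newton polytope of $F$ has an image of positive area. The image of the Newton polytope of one factor has area at least $1/(2c)$, so $\nu^2/(2c)\le4(\deg F)^2$. Thus $c\le\nu\le8(\deg F)^2$. For a lattice with $\nu$ maximal the factors stay irreducible in all larger lattices, and its value of $c$ serves for every $\Lambda$.

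For (ii), it remains to treat $F=\phi(x^v)$ with $v$ primitive. Write $\Lambda\cap\Q v=\Z v/e$, so that $\phi(t^e)$ is reducible. By Capelli's theorem $\phi(t^c)$ is reducible for some $c\mid e$, where either $c=4$ or a root $\eta$ of $\phi$ is a $c$th power in $\Q(\eta)$. In the latter case \eqref{dob} gives $c\le S(F)^{O(1)}$.
\end{proof}

\begin{lemma}\label{gcd}
Let $k\ge2$, and let $G$ and $H$ be non-zero coprime Laurent polynomials over a field, of degree at most $Y\geq1$ and width at most $w$. If $\rho(a)/Y$ is large in terms of $k$, then $G_a$ and $H_a$ have $O(wY/\rho(a))$ common non-zero roots, counted with multiplicity.
\end{lemma}

\begin{proof}
Translate both supports so that they contain $0$, and let $\mathcal P$ be the convex hull of their union. Let $\mathcal L_s$ be the space of polynomials supported on $s\mathcal P$. By Ehrhart's theorem, its dimension $E(s)$ is a polynomial in the integer $s\ge0$ of degree at most $k$. Take $s=\lfloor\rho(a)/(5Y)\rfloor$.

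If $UG$ and $UH$ both lie in $\mathcal L_{s-1}$, then the Newton polytope of $U$ plus $\mathcal P$ lies in $(s-1)\mathcal P$, so $U\in\mathcal L_{s-2}$. As $G$ and $H$ are coprime, the codimension of $G\mathcal L_{s-1}+H\mathcal L_{s-1}$ in $\mathcal L_s$ is therefore at most
\[
E(s)-2E(s-1)+E(s-2)\ll E(s)/s^2.
\]
The last bound follows by Lagrange interpolation at $k+1$ well-spaced integers in $[0,s]$, at which $0\le E\le E(s)$.

The weights on $s\mathcal P$ lie in $[-sw,sw]$. Hence some interval of length $O(w/s)$ contains the weights of more monomials than this codimension. A non-zero combination of these monomials lies in the ideal $(G,H)$. Their weights are distinct since $4sY<\rho(a)$. So $(G_a,H_a)$ contains a non-zero polynomial of degree $O(w/s)$.
\end{proof}

We shall use two standard facts. By Gelfond's inequality, each factor $G$ of $F$ in $\Z[x^{\pm1}]$ satisfies $S(G)\le S(F)^{O(1)}$ after multiplication by a monomial. Also, suppose that a lattice $\Lambda\subset c^{-1}\Z^k$ of rank $k'$ contains $k'$ independent vectors of norm at most $Y\ge2$. Then it has a basis of norm $O(Y)$, and by Cramer's rule the passage to this basis distorts norms by a factor at most $(cY)^{O(1)}$.

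It is now convenient to consider sequences of data depending on a parameter $N\to\infty$, with $k$ fixed. Assertions are made for large $N$. A quantity is \emph{small} if it is at most $N^{o(1)}$, uniformly in any auxiliary indices. A rational vector is small if its norm and denominator are, and $F\in\Z[x^{\pm1}]$ is small if $S(F)$ is. We call $a$ \emph{generic} if
\[
|a|\le N^{1+o(1)}\quad\text{and}\quad\rho(a)\ge N^{\epsilon}\ \text{ for some fixed }\epsilon>0.
\]
For generic $a$, distinct small rational vectors have distinct weights. A change of lattice as above, with $\Lambda\subset\Lambda_a$ and with $c$ and $Y$ small, preserves smallness and genericity. Non-generic vectors will be handled by a descent in Section~\ref{one}.

Let $F$ be small, irreducible and not cyclotomic, and let $a$ be generic. Multiply $F$ by a monomial so that its term of least weight is constant, and pass to the lattice of integer points in the span of its support. Then either $F$ is a polynomial in one variable, or we are in the following \emph{standard situation}:
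\begin{quote}
$F$ is small and irreducible, its Newton polytope has dimension $k\ge2$, its term of least weight is constant, and $a$ is generic.
\end{quote}
In this situation we write $f=F_a$ and $n=\deg f$. Then $n\le k|a|\deg F$, and $|a|/n$ is small by Cramer's rule. Put
\[
\theta_i=x_i\frac{\partial}{\partial x_i},\qquad \theta=\sum_i a_i\theta_i,\qquad \Delta=\theta F,
\]
so that $\Delta_a=tf'(t)$.

Suppose that we cut $F=F_0+F_1$ between two terms $x^{v_0}$ and $x^{v_1}$ of consecutive weights $e_0$ and $e_1=e_0+\gamma$, with $F_0$ containing the terms of weight at most $e_0$. Put $T_i=F_i^2x^{-v_0-v_1}$. Then
\begin{equation}\label{weights}
\text{$T_0$ has weights in $[-2n,-\gamma]$ and $T_1$ has weights in $[\gamma,2n]$.}
\end{equation}
At a root $\alpha$ of $f$, the polynomials $(T_0)_a$ and $(T_1)_a$ take the same value $\tau$. Hence, at each place $w$ of $\Q(\alpha)$,
\begin{equation}\label{temper}
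|\tau|_w\le c_w\min(|\alpha|_w,|\alpha|_w^{-1})^{\gamma},
\end{equation}
where $c_w=\|F\|^2$ if $w$ is archimedean and $c_w=1$ otherwise. By the product formula,
\begin{equation}\label{gap}
(F_0)_a(\alpha)=0\quad\text{if }\gamma\,\mathrm h(\alpha)>\log\|F\|.
\end{equation}

\begin{lemma}\label{indep}
In the standard situation, let $H\in\Q[x^{\pm1}]$ have small degree, with $F\nmid H$. Then every common root of $f$ and $H_a$ is a root of unity.
\end{lemma}

\begin{proof}
Let $\alpha$ be a root of $f$ of degree $d$ that is not a root of unity. Cut $F$ into blocks at all gaps longer than $\log\|F\|/\mathrm h(\alpha)$. By \eqref{gap}, the specialization of each block vanishes at $\alpha$. By \eqref{dob}, each block has width at most $dN^{o(1)}$.

Suppose there are at least two blocks. They have no common factor, since $F$ is irreducible and they have smaller width than $F$. Multiply each by a monomial so that its least weight is $0$. The first block is coprime to some linear combination of the others, and Lemma~\ref{gcd} gives $d\le dN^{o(1)}/\rho(a)$, which is false. So there is one block, and $n\le dN^{o(1)}$. Since $H$ has width at most $nN^{o(1)}$, Lemma~\ref{gcd} shows that $f$ and $H_a$ have fewer than $d$ common roots. Thus $H_a(\alpha)\ne0$.
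\end{proof}

From now on $F_i$, $T_i$, $e_i$, $\gamma$ and $\tau$ refer to the cut at a longest gap. Thus $\gamma\ge n/S(F)^{O(1)}$. Neither $F_0$ nor $\Delta$ is divisible by $F$, as both are non-zero and have width less than $n$.

\begin{lemma}\label{prime}
In the standard situation there is a small odd prime $p$, dividing no non-zero coefficient of $F$, such that $F$ is coprime modulo $p$ to each of
\[
\Delta,\qquad F_0,\qquad \Phi=\big(F(x_1^p,\dots,x_k^p)-F^p\big)/p.
\]
\end{lemma}

\begin{proof}
For primitive $v$ with $|v|\le2\deg F$, let $F^{(v)}$ be the sum of the terms of $F$ with exponent in $\Z v$. It is non-zero and coprime to $F$. Put $H=\Delta F_0\prod_vF^{(v)}$. After clearing monomial denominators, the resultants of $F$ and $H$ with respect to $x_1,\dots,x_k$ are non-zero and small. By Chebyshev's estimate, there is a small prime $p>8(\deg F)^2$ dividing none of these resultants and no non-zero coefficient of $F$. Then $F$ and $H$ are coprime modulo $p$.

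Suppose that $F=GU$ and $\Phi=GV$ over $\overline\F_p$, with $G$ irreducible. We have $\theta_i\Phi=(\theta_iF)^p-F^{p-1}\theta_iF$ modulo $p$. In the function field of $G=0$ it follows that
\[
\theta_iF=U\theta_iG,\quad(\theta_iF)^p=V\theta_iG,\quad
\Delta=U\theta G\ne0,\quad\Delta^p=V\theta G.
\]
So $c_i=\theta_iG/\theta G$ satisfies $c_i^p=c_i$ and lies in $\F_p$. The polynomial $\theta_iG-c_i\theta G$ is divisible by $G$ and supported within the support of $G$, so it is a constant multiple of $G$. Hence every difference $v$ of two exponents of $G$ is congruent to $(a\cdot v)(c_1,\dots,c_k)$ modulo $p$. These differences have norm at most $2\deg F$, and $p>8(\deg F)^2$, so they are proportional over $\Q$. Thus $G$ is a unit times a polynomial in some $x^v$ with $v$ as above. It then divides $F^{(v)}$, a contradiction.
\end{proof}

\begin{lemma}\label{noncyc}
If $F$ is small, irreducible and not cyclotomic, and $a$ is generic, then $F_a$ has a non-zero root that is not a root of unity.
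\end{lemma}

\begin{proof}
This is clear in one variable, so assume the standard situation and take $p$ from Lemma~\ref{prime}. Suppose that all roots of $f$ are roots of unity. A simple root of $f$ modulo $p$ lifts to a root $\zeta$ that is unramified over $\Q_p$. The order of $\zeta$ is prime to $p$, so $f(\zeta^p)=0$ and $\Phi_a(\zeta)=0$. A root of multiplicity $\mu\ge2$ modulo $p$ is a root of $\Delta_a^2$ of multiplicity at least $\mu$. Hence $f$ divides $(\Delta^2\Phi)_a$ modulo $p$. Lemma~\ref{gcd} over $\F_p$ gives $n\le nN^{o(1)}/\rho(a)$, which is false.
\end{proof}

\section{A theorem on the traces of powers of a root}\label{traces}

Throughout, $\Tr$ is the trace from $\Q(\alpha)$ to $\Q$.

\begin{theorem}\label{sparse}
In the standard situation, let $\alpha$ be a root of $f$. There is a small $B\in\Z[x^{\pm1}]$, not divisible by $F$, such that the number of integers $e\in[0,4n]$ with $\Tr(B_a(\alpha)\alpha^e)\ne0$ is small.
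\end{theorem}

The proof uses a lemma from linear algebra. It says that a rational subspace of low height which is nearly stable under multiplication by the index of the coordinate is close to a coordinate subspace. For a vector $y=(y_j)$ we write $\|y\|=\sum|y_j|$.

\begin{lemma}\label{coord}
Let $J\ge2$ and $A\ge1$ be integers, and let $U\subset U'$ be subspaces of $\Q^J$, with coordinates indexed by $0\le j<J$. Suppose that
\begin{itemize}
\item[(i)] $U$ has a basis of integer vectors $y$ with $\sum\log\|y\|\le\Theta$;
\item[(ii)] $\big(\binom jiy_j\big)_j\in U'$ whenever $y\in U$ and $0\le i<A$;
\item[(iii)] $\dim U'/U\le\Theta/A$.
\end{itemize}
Then there is a set $\Sigma$ of $\dim U$ coordinates such that the projection of $U$ to the coordinates outside $\Sigma$ has dimension $O(\Theta(\log J)^3/A)$.
\end{lemma}

\begin{proof}
Write $y(z)=(z^jy_j)_j$. Let $\ell$ be a prime and $\zeta$ a primitive $\ell$th root of unity. Suppose that the vectors $y(\zeta)$, $y\in U$, span a space of dimension $\sigma$ modulo $U\otimes\C$. Form a matrix whose columns are the basis in (i) and the vectors $y(z)$ for $\sigma$ members of that basis, chosen so that the columns are independent at $z=\zeta$. Let $\Psi\in\Z[z]$ be a maximal minor with $\Psi(\zeta)\ne0$. Then $|\Psi|\le e^{2\Theta}$ on the unit circle.

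By (ii), $y(z)$ is congruent modulo $(z-1)^A$ to an element of $U'\otimes\Q[z]$. By (iii) and multilinearity, $\Psi$ vanishes at $1$ to order at least $A\sigma-\Theta$. Taking the norm of $\Psi(\zeta)$ gives $\ell^{A\sigma-\Theta}\le e^{2\Theta(\ell-1)}$, so $\sigma\le3\ell\Theta/A$.

Let $\Pi_0,\dots,\Pi_{\ell-1}$ be the projections onto the coordinates in the residue classes modulo $\ell$. For a subspace $V$, put
\[
\df_\ell V=\sum_c\dim\Pi_cV-\dim V.
\]
Over $\C$, the space $\bigoplus_c\Pi_cU$ is spanned by the $y(\zeta)$ with $y\in U$ and $\zeta^\ell=1$. Hence $\df_\ell U\le3\ell^2\Theta/A$.

Now define
\[
V^{(\ell)}=\bigoplus_c\Pi_c\{y\in V:\Pi_0y=\dots=\Pi_{c-1}y=0\}.
\]
This space has the same dimension as $V$, and $\df_\ell V^{(\ell)}=0$. Both $V$ and $V^{(\ell)}$ lie in $\bigoplus\Pi_cV$, so their intersection has codimension at most $\df_\ell V$ in each. For any coordinate projection $\Pi$ we have $(V\cap\ker\Pi)^{(\ell)}\subset V^{(\ell)}\cap\ker\Pi$, and hence $\dim\Pi V^{(\ell)}\le\dim\Pi V$. So the operation $V\mapsto V^{(\ell)}$ does not increase any $\df_{\ell'}$.

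Apply these operations to $U$ in succession, for primes $\ell\ll\log J$ whose product exceeds $J$. The resulting space $U^*$ is stable under the projections for all these primes. By the Chinese remainder theorem it is spanned by a set $\Sigma$ of coordinate vectors. The codimension of $U\cap U^*$ in $U$ is at most $\sum_\ell3\ell^2\Theta/A$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sparse}]
\emph{Step 1. Parameters and vectors.} Take $p$ from Lemma~\ref{prime}, and put
\[
m=\big\lceil(3\log N/\log p)^{1/2}\big\rceil,\qquad Q=p^{2m},\qquad J=4n+|a|+1.
\]
Then $Q$ is small, while $p^{m^2}\ge J^2$. Put
\begin{gather*}
Z=\lceil Q+S(F)+\log N+|a|/n\rceil,\\
A=Z^{c_1},\qquad X=Z^{c_2},\qquad r=10m^3A.
\end{gather*}
Here $c_1$ is a large integer depending on $k$, and $c_2$ is a large integer depending on $k$ and $c_1$. Implied constants do not depend on $c_1$ or $c_2$. We call a quantity \emph{moderate} if it is at most $(AZ)^{O(1)}$, and \emph{negligible} if it is at most $(AZ)^{O(1)}X^{k-2}$.

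We may assume $|a_k|=|a|$. Define
\begin{align*}
\cI&=\{v\in\Z^k:\ |v_i|\le X\text{ for }i<k,\ 0\le a\cdot v<n\},\\
\cW(Y)&=\{v\in\Z^k:\ |v_i|\le X+Y\text{ for }i<k,\ |a\cdot v|\le Yn\}.
\end{align*}
Note that $\cW(Y)+v\subset\cW(Y+kZ|v|)$. The set $\cW=\cW(2kZ^3)$ contains $\cI+v$ for $|v|\le Z^2$, and
\begin{equation}\label{sizes}
X^{k-1}/Z\le|\cI|\le|\cW|\le Z^{O(1)}X^{k-1}.
\end{equation}
For the first inequality, extend each integer point of $[0,X]^{k-1}$ to a vector of weight in $[0,|a|)$. At least $X^{k-1}/Z$ of these have weights in one half-open interval of length $n$, and we subtract from them one of least weight.

For $0\le s\le m$ we always write $q=p^s$. Let $\cH_s$ be the group of integer combinations of the $x^v$ with $v\in\cW$ and $q\mid a\cdot v$. Fix an integer $u\le Z^{O(1)}$ with $u\gamma\ge2kZ^3n+QJ$. Define additive maps $y_{s,i}$ on $\cH_s$ by
\[
y_{s,i}(x^v)=\bigg(\binom ji\Tr\big(\tau^u\alpha^{(a\cdot v+Qj)/q}\big)\bigg)_{0\le j<J}.
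\]
By \eqref{temper}, the numbers whose traces are taken are algebraic integers with all conjugates at most $\|F\|^{2u}$ in absolute value. So these are integer vectors, and
\begin{equation}\label{height}
\|y_{s,i}(x^v)\|\le e^{h_0}J^i,\qquad\text{where }1\le h_0\le Z^{O(1)}.
\end{equation}
Let $U_i\subset\Q^J$ be the span of the images of the $y_{s,i'}$ with $0\le s\le m$ and $0\le i'\le i$. By the \emph{length} of a finite abelian $p$-group we mean the logarithm to base $p$ of its order; the \emph{colength} of a subgroup is the length of the quotient. Steps 2 to 5 prove the following.

\smallskip\noindent
\textbf{Claim.} \emph{For $0\le s\le m$ and $1\le i\le2A$, we have $y_{s,i}(H)\in U_{i-1}+p^{m^2i}\Z^J$ for all $H$ in a subgroup of $\cH_s$ of negligible colength.}
\smallskip

\emph{Step 2. Lifts of Frobenius.} Put
\[
\mathcal R=(\Z/p^r\Z)[x^{\pm1}]/(F),\qquad\cB=\mathcal R[1/\Delta].
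\]
Both rings are flat over $\Z/p^r\Z$, since $F$ is non-zero modulo $p$. Call an element \emph{regular} if it is not a zero divisor modulo $p$. By flatness, multiplication by a regular element is injective. By Lemma~\ref{prime}, the elements $\Delta$, $T_0$ and $\Phi$ are regular. In particular $\mathcal R\subset\cB$. Let $\cB_D$ be the span of the $x^v\Delta^{-l}$ with $|v|\le D$ and $0\le l\le D$.

For $1\le s\le m$ we solve
\begin{equation}\label{hensel}
F(x_1^qE_s^{a_1},\dots,x_k^qE_s^{a_k})=0,\qquad E_s=1+z,\quad z\in p\cB.
\end{equation}
Write $x^q=(x_1^q,\dots,x_k^q)$. The left side expands as $F(x^q)+\Delta(x^q)z+\cdots$. We have $\Delta(x^q)\equiv\Delta^q\pmod p$ and
\[
F(x^q)=F(x^{q/p})^p+p\Phi(x^{q/p})\equiv F^q+p\Phi^{q/p}\pmod{p^2}.
\]
After division by $\Delta^q$, equation \eqref{hensel} therefore takes the form
\[
z=pb_0+pb_1z+\sum_{l\ge2}b_lz^l,
\]
where all $b_l\in\cB_{Z^2}$ and $b_0\equiv-\Phi^{q/p}\Delta^{-q}\pmod p$. The right side is a $p$-adic contraction on $p\cB$, and it preserves the set
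\[
\mathcal Z=\sum_{j\ge1}p^j\cB_{(2j-1)Z^2}.
\]
So there is a solution $z\in\mathcal Z$. The set $\mathcal C=\Z+\mathcal Z$ is a subring of $\cB$, it lies in $\cB_{2rZ^2}$, and it contains all the $E_s^{\pm1}$. Also $E_s=1+p\eta_s$, where $\eta_s\in\cB_{2rZ^2}$ is congruent to $b_0$ modulo $p$ and hence regular.

Put $E_0=1$ and $\varepsilon_s=E_s^{Q/q}$. As $p$ is odd, for $s\ge1$ we have $\varepsilon_s=1+p^{2m-s+1}\omega_s$, where $\omega_s\equiv\eta_s\pmod p$ is an integer polynomial in $\eta_s$ of degree at most $Q$. Consequently, for a moderate $D$ and $0\le s<s'\le m$,
\begin{equation}\label{nodes}
\varepsilon_{s'}-\varepsilon_s=p^{2m-s'+1}\times(\text{a regular element of }\cB_D).
\end{equation}

\emph{Step 3. A formula for the traces.} The conjugates $\beta$ of $\alpha$ in $\overline\Q_p$ are units. Let $\cS$ be the set of those for which $f'(\beta)$ is a unit. They are unramified by Hensel's lemma, and the Frobenius automorphism $\varphi$ permutes them. For the other conjugates,
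\begin{equation}\label{bad}
|f'(\beta)|_p\le p^{-1/2}\qquad(\beta\notin\cS).
\end{equation}
This is clear if $\Q_p(\beta)$ is unramified. If its ramification index is $e\ge2$, then $f'(\beta)$ lies in the different, whose valuation is at least $(e-1)/e$.

For $\beta\in\cS$, the substitution $x_i=\beta^{a_i}$ defines a homomorphism $g\mapsto g[\beta]$ from $\cB$ to the unramified integers modulo $p^r$. By \eqref{hensel} and the uniqueness in Hensel's lemma,
\[
\varphi^s(\beta)\equiv\beta^qE_s[\beta]\pmod{p^r}.
\]
Define additive maps $\lambda_j$ on $\cB$ and $\pi_s\colon\cH_s\to\cB$ by
\begin{gather*}
\lambda_j(g)=\sum_{\beta\in\cS}g[\beta]\beta^{Qj},\\
\pi_s(x^v)=T_0(x_1^qE_s^{a_1},\dots,x_k^qE_s^{a_k})^u\,x^vE_s^{a\cdot v/q}.
\end{gather*}
Call $H=\sum c_vx^v\in\cH_s$ \emph{clean} if $\sum c_v\beta^{a\cdot v/q}\equiv0\pmod{p^r}$ for every conjugate $\beta\notin\cS$. For clean $H$ only $\cS$ contributes to the trace modulo $p^r$, and in the sum over $\cS$ we may replace $\beta$ by $\varphi^s(\beta)$. This gives
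\begin{equation}\label{formula}
y_{s,i}(H)_j\equiv\lambda_j\bigg(\pi_s(H)\binom ji\varepsilon_s^j\bigg)\pmod{p^r}\qquad(H\text{ clean}).
\end{equation}

\emph{Step 4. The images of the $\pi_s$ nearly coincide.} Let $\cV$ and $\cV(Y)$ be the subgroups of $\mathcal R$ generated by the monomials with exponents in $\cI$ and in $\cW(Y)$. A non-zero multiple of $F$ modulo $p$ has width at least $n$. So the monomials from $\cI$ are independent in $\cB/p\cB$, and $\cV$ has length $r|\cI|$. We assert that
\begin{equation}\label{folner}
\cV(Y)/\cV\ \text{ has negligible length for moderate }Y\geq1.
\end{equation}
Indeed, the number of $v\in\cW(Y)$ with $\max_{i<k}|v_i|>X-2\deg F$ is negligible. Consider any other $v\in\cW(Y)$. If its weight is at least $n$, division by the top term of $F$ expresses $x^v$ through monomials from $\cW(Y)$ of smaller, non-negative weight. If its weight is negative, division by the constant term expresses it through monomials from $\cW(Y)$ of larger weight, less than $n$. Iterating proves \eqref{folner}.

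Next, the clean elements have negligible colength in $\cH_s$. To see this, write each exponent as $v=qv'+v''$ with $0\le v_i''<q$. Choose a moderate $Y$ such that all $v'$ lie in $\cW(Y)$ and $\Delta^{2r}\cV\subset\cV(Y)$. By \eqref{bad}, for each $v''$ the vectors $(\beta^{a\cdot v/q})_{\beta\notin\cS}$ modulo $p^r$ lie in a homomorphic image of $\cV(Y)/\Delta^{2r}\cV$. This group has negligible length, by \eqref{folner} and the regularity of $\Delta$. There are at most $q^k$ choices of $v''$.

Finally, $\pi_s(\cH_s)$ has length at least $r|\cI|$. Let $[G]_q$ denote the sum of the terms of $G$ of weight divisible by $q$. Modulo $p$, the binomial coefficient $\binom{e-1}{q-1}$ is $1$ if $q\mid e$ and $0$ otherwise. So $[G]_q$ is congruent to the coefficient of $z^{q-1}$ in
\[
(1+z)^{-1}G\big(x_1(1+z)^{a_1},\dots,x_k(1+z)^{a_k}\big).
\]
This substitution turns $F$ into $F+\Delta z+\cdots$, and therefore
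\[
[x^vF^{q-1}]_q\equiv x^v\Delta^{q-1}\pmod{(p,F)}.
\]
For $v\in\cI$ the left side lies in $\cH_s$. Thus the image of $\pi_s(\cH_s)$ in $\cB/p\cB$ contains the $|\cI|$ independent elements $T_0^{qu}\Delta^{q-1}x^v$. The bound on the length follows by flatness.

\emph{Step 5. Interpolation.} Fix $s$ and $i$ as in the Claim. For indeterminates $z_0,\dots,z_m$ put
\[
\delta=\prod_{s'<s''}(z_{s''}-z_{s'}),\qquad P=\prod_{s'\ne s}(z_s-z_{s'}).
\]
For $j\ge0$, let $R_j$ be the sum of the residues at $z_0,\dots,z_m$ of
\[
\frac{z^j}{(z-z_s)\prod_{s'=0}^m(z-z_{s'})^i}.
\]
Expansion at infinity shows that $R_j\in\Z[z_0,\dots,z_m]$. On the other hand, computing the residues shows that $R_j$ is $\binom jiz_s^{j-i}P^{-i}$ plus a combination of the $\binom j{i'}z_{s'}^{j-i'}$ with $i'<i$. The coefficients are independent of $j$ and lie in $\delta^{-2i}\Z[z_0,\dots,z_m]$. Hence
\begin{equation}\label{hermite}
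\delta^{2i}\bigg(\binom jiz_s^j-z_s^iP^iR_j\bigg)=\sum_{s'=0}^m\sum_{i'<i}\kappa_{s',i'}\binom j{i'}z_{s'}^j,
\end{equation}
with $\kappa_{s',i'}\in\Z[z_0^{\pm1},\dots,z_m^{\pm1}]$ independent of $j$.

Substitute $z_{s'}=\varepsilon_{s'}$ for all $s'$. Then the $\kappa_{s',i'}$ lie in $\mathcal C$. By \eqref{nodes}, $P\in p^{m^2}\cB$ and $\delta^{2i}=p^\mu\omega$, where $\mu\le4m^3i$ and $\omega$ is a regular element of $\cB_D$ for a moderate $D$. Note that $\mu+m^2i\le r$.

For suitable moderate $D$ and $Y$, the group $\cV^+=\Delta^{-D}\cV(Y)$ contains $\mathcal C\cV$, $\omega\cV$ and all the $\pi_{s'}(\cH_{s'})$. Its length exceeds $r|\cI|$ by a negligible amount. By Step~4, the image $\cV_{s'}$ under $\pi_{s'}$ of the clean elements has negligible colength in $\cV^+$. It follows that
\[
\cV^-=\{g\in\cV:\ \kappa_{s',i'}g\in\cV_{s'}\text{ for all $s'$ and all $i'<i$}\}
\]
has negligible colength in $\cV$. So $\omega\cV^-$ has negligible colength in $\cV^+$, and the clean $H$ with $\pi_s(H)\in\omega\cV^-$ form a subgroup of negligible colength in $\cH_s$.

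For such an $H$, write $\pi_s(H)=\omega g$ with $g\in\cV^-$, and $\kappa_{s',i'}g=\pi_{s'}(H_{s',i'})$ with $H_{s',i'}$ clean. Multiply \eqref{hermite} by $g$, apply $\lambda_j$, and use \eqref{formula}. We obtain
\[
p^\mu y_{s,i}(H)\equiv\sum_{s'=0}^m\sum_{i'<i}y_{s',i'}(H_{s',i'})\pmod{p^{\mu+m^2i}}.
\]
Division by $p^\mu$ proves the Claim.

\emph{Step 6. Determinants.} Put $U_{-1}=0$, $L_i=U_i\cap\Z^J$ and $d_i=\dim U_i/U_{i-1}$. For each $i\le2A$ choose $d_i$ of the vectors $y_{s,i}(x^v)$ forming a basis of $U_i/U_{i-1}$. By the Claim, they generate a group of negligible length in the quotient of $L_i/L_{i-1}\cong\Z^{d_i}$ by $p^{m^2i}$. So the subgroup they generate in $L_i/L_{i-1}$ has index at least $p^{m^2id_i}e^{-\Gamma}$, with $\Gamma$ negligible. By \eqref{height}, Hadamard's inequality and $p^{m^2}\ge J^2$, the covolumes satisfy
\[
\log\det L_i-\log\det L_{i-1}\le d_i(h_0-i\log J)+\Gamma.
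\]
Since $\det L_{2A}\ge1$, summation gives
\[
\sum_{i\le2A}id_i\le h_0\sum_{i\le2A}d_i+3A\Gamma.
\]
We take $c_2$ so large that $A\Gamma\le X^{k-1}$. The terms with $i\ge2h_0$ on the right contribute at most half of the left side. For the other terms we use $d_i\le(m+1)|\cW|$ and \eqref{sizes}. Hence
\begin{equation}\label{total}
\sum_{i\le2A}(i+1)d_i\le Z^{O(1)}X^{k-1}.
\end{equation}
The factor $Z^{O(1)}$ here is independent of $A$.

\emph{Step 7. Construction of $B$.} By \eqref{height} and \eqref{total}, Lemma~\ref{coord} applies to $U_A\subset U_{2A}$ with $\Theta=Z^{O(1)}X^{k-1}$. It provides a set $\Sigma$ of small cardinality such that the projection of $U_A$ to the other coordinates has dimension at most $Z^{O(1)}X^{k-1}/A$.

Since $\Delta$ is non-zero modulo $p$, some $a_l$ is prime to $p$. Let $\xi$ be whichever of $x_l^{\pm1}$ has weight $-|a_l|$. For a polynomial $B_0$ supported on $\cI$, consider the equations
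\[
y_{0,0}(\xi^cB_0)_j=0\qquad(0\le c<Q,\ j\notin\Sigma).
\]
The rank of this system is at most $QZ^{O(1)}X^{k-1}/A$. By \eqref{sizes} this is less than $|\cI|$ if $c_1$ is large. By \eqref{height} and Cramer's rule, there is a small non-zero solution $B_0$ with integer coefficients. Its width is less than $n$, so $F$ does not divide $B=T_0^uB_0$. Every integer $e\in[0,4n]$ has the form $Qj-c|a_l|$ with $0\le c<Q$ and $0\le j<J$, and $\Tr(B_a(\alpha)\alpha^e)=0$ unless $j\in\Sigma$. This leaves at most $Q|\Sigma|$ values of $e$.
\end{proof}

\section{Passage to polynomials in one variable}\label{one}

We first show that, after a change of $B$, the non-zero traces occur only at the weights of small rational vectors.

\begin{lemma}\label{rational}
In the standard situation, let $\alpha$ be a root of $f$. There is a small $B'\in\Z[x^{\pm1}]$, not divisible by $F$, such that every integer $e\in[0,n]$ with $\Tr(B'_a(\alpha)\alpha^e)\ne0$ equals $a\cdot v$ for a small $v\in\Q^k$.
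\end{lemma}

\begin{proof}
Take $B$ from Theorem~\ref{sparse}, and let $\mathcal E\subset[0,4n]$ be the set of exceptional integers there. Choose a small integer $u$ with $u\gamma\ge n+k|a|\deg B$, and put $B'=BT_0^u$. Suppose that $0\le e\le n$ and that $\xi=B'_a(\alpha)\alpha^e$ has non-zero trace. By \eqref{temper}, $\xi$ is an algebraic integer and $\log|\Tr\xi|$ is small. So we can find more than $|\mathcal E|$ small primes $\ell$ that do not divide $\Tr\xi$. For each of them $\Tr\xi^\ell\ne0$, because $\Tr\xi^\ell\equiv\Tr\xi\pmod\ell$. Now
\[
\xi^\ell=B_a(\alpha)\cdot\tau^{\ell u}\cdot B_a(\alpha)^{\ell-1}\alpha^{\ell e}.
\]
The last factor is a combination of powers $\alpha^{e'}$ with $|e'|\le\ell u\gamma$. Multiply it by $\tau$ a total of $\ell u$ times, using $T_0$ on a power with $e'\ge2n$ and $T_1$ on a power with $e'<2n$. By \eqref{weights}, an exponent in $[0,4n]$ stays there, and any other exponent enters this interval or moves at least $\gamma$ closer to it. Thus $\xi^\ell$ is a combination of numbers $B_a(\alpha)\alpha^{e'}$, where $e'=\ell e+a\cdot v\in[0,4n]$ and $v\in\Z^k$ is small. One of these $e'$ lies in $\mathcal E$. Two primes $\ell\ne\ell'$ must give the same element of $\mathcal E$, and then $(\ell-\ell')e$ is the weight of a small integer vector.
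\end{proof}

\begin{theorem}\label{generic}
Let $a$ be generic, and let $F$ be small, not cyclotomic, and irreducible along $a$. Then $\K F_a$ is irreducible.
\end{theorem}

\begin{proof}
In one variable this follows from the definition, so assume the standard situation. By Lemma~\ref{noncyc}, $f$ has a root $\alpha$ that is not a root of unity. Write $f=g_1g_2$, where $g_1$ is the minimal polynomial of $\alpha$. With $B'$ as in Lemma~\ref{rational}, put
\[
w(t)=\sum_{g_1(\beta)=0}B'_a(\beta)\,\frac{tf(t)}{t-\beta}.
\]
Then $g_2\mid w$ and $w(\alpha)=(B'\Delta)_a(\alpha)$. If $f=\sum c_et^e$, the coefficient of $t^j$ in $w$, for $j\ge1$, is
\[
\sum_{e\ge j}c_e\Tr\big(B'_a(\alpha)\alpha^{e-j}\big).
\]
By Lemma~\ref{rational}, $w=W_a$ for a polynomial $W$ whose exponents are small vectors of $\Lambda_a$. Let $\Lambda$ be the lattice generated by these vectors and $\Z^k$. We need no bound on its index. Let $H$ be $W(W-B'\Delta)$, multiplied by a small monomial so that all weights are non-negative. Then $H_a=fg$ with $g\in\Q[t]$.

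We lift this divisibility to $\Q[\Lambda]$. Choose a small positive integer $\kappa$ with $\kappa\gamma>\deg g$, and put $G=(F_0^\kappa-(-F_1)^\kappa)/F$. Then
\[
(HG)_a=g\,(F_0^\kappa)_a-g\,((-F_1)^\kappa)_a.
\]
The first term has degree less than $\kappa e_1$, and the second is divisible by $t^{\kappa e_1}$. So $g\,(F_0^\kappa)_a=V_a$, where $V$ is the sum of the terms of $HG$ of weight less than $\kappa e_1$. It follows that $(HF_0^\kappa-FV)_a=0$. Each exponent occurring here is a small integer vector plus at most two exponents of $W$, and so is small. Distinct small vectors have distinct weights. Hence $HF_0^\kappa=FV$.

By hypothesis $F$ is prime in $\Q[\Lambda]$, and it does not divide $F_0$. So it divides $W$ or $W-B'\Delta$. In the first case $(B'\Delta)_a(\alpha)=w(\alpha)=0$, contrary to Lemma~\ref{indep}. In the second case $g_2$ divides $(B'\Delta)_a$, and Lemma~\ref{indep} shows that all roots of $g_2$ are roots of unity. Thus $\K f=g_1$.
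\end{proof}

It remains to remove the assumption that $a$ is generic. We do this by passing from a counterexample to a smaller one.

\begin{proof}[Proof of Theorem~\ref{main}]
If $F$ is a unit times $\phi(x^v)$, then $F_a$ is a unit times $\phi(t^{a\cdot v})$, and the theorem follows from the definitions. So suppose that the Newton polytope of $F$ has dimension at least $2$, and let $c$ be as in Lemma~\ref{isog}(i). Whether $F$ is irreducible along $a$ then depends only on $a$ modulo $c$.

Call $a$ \emph{bad} for $F$ if $F$ is irreducible along $a$ but $\K F_a$ is not irreducible. If the ``if'' part of the theorem is false, then for every integer $\nu\geq2$ there is an $F$ having a bad vector with $\rho(a)>R:=S(F)^\nu$. For this $F$, choose such an $a$ with $N=|a|$ minimal. Since $N\ge\rho(a)$, we have $N\to\infty$ as $\nu\to\infty$, and $F$ is small.

The lattice $\{v\in\Z^k:a\cdot v=0\}$ has $k-1$ successive minima, all at most $N$. Pass to a subsequence along which their logarithms, divided by $\log N$, converge. Let $l$ be the number of limits equal to $0$. If $l=0$, then $a$ is generic, contrary to Theorem~\ref{generic}. So $l\ge1$ and $R$ is small. There are $l$ independent small vectors orthogonal to $a$. For some fixed $\epsilon>0$, every integer vector orthogonal to $a$ and outside their span has norm at least $N^\epsilon$.

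The integer vectors orthogonal to these $l$ vectors form a lattice $M\Z^{k'}$, where $k'=k-l$ and $M$ is a $k\times k'$ matrix with small entries. Write $a=Mb$. Then $b$ is generic. Indeed $|b|\le N^{1+o(1)}$, and if $b\cdot v=0$ with $v\in\Z^{k'}$ non-zero, then $M\operatorname{adj}(M^TM)v$ is orthogonal to $a$ and outside the span above.

The polynomial $F'=F(x^M)$ in $k'$ variables is small, and $F'_b=F_a\ne0$. Count factors with multiplicity. By Theorem~\ref{generic}, if $F'$ has exactly one non-cyclotomic irreducible factor, then this factor is not irreducible along $b$. So by Lemma~\ref{isog}(ii) there is in every case a small positive integer $c'$ such that the number of non-cyclotomic irreducible factors of $F'$ in $\Q[\Lambda]$, where $\Lambda=\Lambda_b\cap c'^{-1}\Z^{k'}$, is different from $1$.

Choose $b'\equiv b\pmod{cc'}$ with $|b_i'-N^{i/(2k)}|\le cc'$ for $1\le i\le k'$, and put $a'=Mb'$. Then $\rho(b')\gg N^{1/(2k)}$, so $b'$ is generic. Also $\Lambda\subset\Lambda_{b'}$. By Lemma~\ref{noncyc}, each non-cyclotomic factor of $F'$ in $\Q[\Lambda]$ contributes a non-cyclotomic factor to $F'_{b'}=F_{a'}$. The cyclotomic factors contribute none. Hence $\K F_{a'}$ is a unit or is reducible. Since $a'\equiv a\pmod c$, the vector $a'$ is bad.

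If $|v|\le R$ and $a'\cdot v=0$, then $M^Tv$ is small and orthogonal to $b'$, so it is zero. Then $a\cdot v=0$, and so $v=0$. Thus $\rho(a')>R$. But $|a'|\le N^{1/2+o(1)}<N$, contradicting the minimality of $N$.

For the ``only if'' part, suppose that $F$ is not irreducible along $a$. By Lemma~\ref{isog}, it has at least two irreducible factors in $\Q[\Lambda_a\cap c^{-1}\Z^k]$, and each is non-cyclotomic and irreducible along $a$. In a suitable basis of this lattice they have size $S(F)^{O(1)}$, and $\rho(a)$ changes by a factor at most $S(F)^{O(1)}$. After enlarging $C$, the part already proved shows that each contributes an irreducible factor to $\K F_a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{conj}]
We use two published results. The first is the case $k=1$ \cite[Theorem~1]{S65}: for an irreducible non-cyclotomic $\phi\in\Q[t^{\pm1}]$, every positive integer $e$ has a divisor $e'$, bounded in terms of $\phi$, such that the irreducible factors of $\phi(t^{e'})$ stay irreducible under $t\mapsto t^{e/e'}$. The second is the theorem of Bombieri and Zannier (see the appendix to \cite{S00}, and \cite[Theorem~1.6]{BMZ}): if $G,H\in\Q[x^{\pm1}]$ are coprime and $\rho(a)$ is large in terms of them, then all common non-zero roots of $G_a$ and $H_a$ are roots of unity.

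By Lemma~\ref{isog}(i) and the first result, there is a positive integer $c=c(F)$ such that, for large $\rho(a)$, every non-cyclotomic irreducible factor of $F$ in $\Q[\Lambda_a\cap c^{-1}\Z^k]$ is irreducible along $a$. Only finitely many lattices arise. Write each as $(M^T)^{-1}\Z^k$, so that $a=Mb$ with $\rho(b)$ large. By Theorem~\ref{main} each $\K P_b$ is irreducible, and by the second result distinct $P$ give distinct $\K P_b$.

The remaining $a$ lie in finitely many lattices $M'\Z^{k-1}$. We apply induction on $k$ to the non-zero polynomials $F(x^{M'})$, multiply the resulting matrices on the left by $M'$, and append a zero column. The case $k=0$ is trivial.
\end{proof}

\section{Applications}\label{apps}

In the examples $k=2$, the variables are $x$ and $y$, and $a_1$ and $a_2$ are coprime positive integers. Then $\rho(a)=|a|$, and the lattices between $\Z^2$ and $\Lambda_a$ are obtained by adjoining a vector $(a_2,-a_1)/e$. By Capelli's theorem, an absolutely irreducible $F$ is irreducible along $a$ provided that
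\begin{equation}\label{criterion}
x^{a_2}y^{-a_1}\text{ is not an $\ell$th power in $L$ for any prime $\ell$,}
\end{equation}
where $L$ is the function field of the curve $F=0$ over $\C$.

\vskip5pt\noindent
\textbf{Example 1.} Let $P\in\Z[t]$ be irreducible and non-reciprocal, with $P(0)\ne0$, and put $\widetilde P(t)=t^{\deg P}P(1/t)$. Salem's construction produces the reciprocal polynomials
\[
t^nP(t)\pm\widetilde P(t).
\]
For $F=P(x)y\pm\widetilde P(x)$ we have $L=\C(x)$, and $x^n/y=\mp x^nP/\widetilde P$ has a simple zero. So \eqref{criterion} holds. The non-cyclotomic part of $t^nP\pm\widetilde P$ is therefore irreducible for all $n>S(P)^{C}$, with an absolute constant $C$. No assumption on the position of the roots of $P$ is needed.

\vskip5pt\noindent
\textbf{Example 2.} The polynomial \eqref{eight} is $F_a$ for $F=P-y-y^{-1}$, where $P=s^2-s-4$ and $s=x^2+x^{-2}$. We have
\[
P+2=(x-x^{-1})^2(s+1),\qquad P-2=(x+x^{-1})^2(s-3).
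\]
The functions $s+1$ and $s-3$ have simple zeros and no common zero. So $F$ is absolutely irreducible and $L=\C\big(x,\sqrt{(s+1)(s-3)}\big)$.

At the two places above $x=0$, the order of $x$ is $1$ and the orders of $y$ are $\pm4$. If \eqref{criterion} fails, then $\ell$ divides both $a_2+4a_1$ and $a_2-4a_1$. This forces $\ell=2$, with $a_2$ even and $a_1$ odd, so $y$ is a square in $L$. Since $(y+1)^2/y=P+2$, so is $s+1$. Then $s+1$ or $s-3$ is a square in $\C(x)$, which is false. Thus \eqref{criterion} holds.

Suppose that a root of unity $t$ is a zero of \eqref{eight}. All conjugates of the corresponding $s$ and $P$ lie in $[-2,2]$, so those of $s$ lie in $[-2,-1]\cup\{2\}$. As $s$ is an algebraic integer, $(s,y)$ is $(2,-1)$, $(-1,-1)$ or $(-2,1)$. These cases give respectively the factors
\begin{gather*}
(t+1)^2\ \text{ if $a_2$ is odd},\qquad t^2-t+1\ \text{ if }a_2\equiv3\!\!\pmod6,\\
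(t^2+1)^2\ \text{ if }4\mid a_2,
\end{gather*}
the multiplicities being found by differentiating twice. We conclude that, for all but finitely many coprime pairs $(a_1,a_2)$, the polynomial \eqref{eight} is the product of these factors and one irreducible polynomial. If $\alpha$ is a root of the latter, the trace field $\Q(\alpha+1/\alpha)$ considered in \cite{Fil} has degree
\[
\max(4a_1,a_2)-\begin{cases}0&\text{if }a_2\equiv2\pmod4,\\1&\text{if }\gcd(a_2,6)=1,\\2&\text{otherwise.}\end{cases}
\]

\vskip5pt\noindent
\textbf{Example 3.} Up to a unit, \eqref{pretzel} is $F_a$ for $a=(1,2n)$ and $F=P-y-y^{-1}$, where now $s=x+x^{-1}$ and $P=s^3-4s^2-3s+16$. Here
\[
P+2=(s+2)(s-3)^2,\qquad P-2=(s-2)(s^2-2s-7).
\]
As a function of $x$, $P-2$ has four simple zeros, so $F$ is absolutely irreducible. Above $x=0$ the orders of $y$ are $\pm3$. If \eqref{criterion} fails, then $\ell$ divides $2n+3$ and $2n-3$. So $\ell=3$ divides $n$, and $y=z^3$ with $z\in L$. After multiplying $z$ by a cube root of unity, we may assume that its conjugate over $\C(x)$ is $1/z$. Then $w=z+1/z$ is a rational function of $x$ with $P=w^3-3w$, so $w$ has degree $2$. It follows that $P-2=(w-2)(w+1)^2$ has at most two simple zeros, a contradiction.

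At a root of unity that is a zero of \eqref{pretzel}, all conjugates of $s$ lie in $[-2,1-2\sqrt2]\cup\{2\}$. Hence $s=\pm2$. The value $t=-1$ is not a zero, and $t=1$ is a double zero. So for all sufficiently large $n$, the polynomial \eqref{pretzel} is $(t-1)^2$ times an irreducible polynomial, as the computations reported in \cite{Fil} suggested.

\end{document}
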